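\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\EE{\mathbb{E}}
\def\PP{\mathbb{P}}
\def\bE{\mathbf{E}}
\def\bP{\mathbf{P}}
\def\be{\mathbf{e}}
\def\bG{\mathbf{G}}
\def\cB{\mathcal{B}}
\def\cL{\mathcal{L}}
\def\cR{\mathcal{R}}
\def\osc{\operatorname{osc}}

\begin{document}

\title[Diffusions with weak random drift in the plane]{Invariance principle for diffusions with weak random drift in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the equation $dX(t)=\lambda b(X(t))dt+d\cB(t)$ in $\RR^2$, where $b$ is a stationary isotropic random vector field with finite range of dependence. The field need not be a gradient or divergence free. For small $\lambda$ we prove a quenched invariance principle. This settles the critical dimension, which lies between the regime of Sinai and Brox ($d=1$) and that of Bricmont--Kupiainen and Sznitman--Zeitouni ($d\ge3$). We also show that the effective disorder decays like $1/\log t$, with a universal constant. As a consequence, the mollified planar equation with weak white noise drift converges to a Brownian motion which is independent of the driving noise.
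\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A particle on the line which is pushed by a centered random force moves very slowly. Sinai \cite{Sinai} discovered this for random walks. Brox \cite{Brox} proved it for the diffusion
\begin{equation}\label{brox}
dX(t)=-\tfrac12\dot W(X(t))dt+d\cB(t),
\end{equation}
where $\dot W$ is a white noise and $\cB$ is an independent Brownian motion: the displacement at time $t$ is of order $(\log t)^2$. Hu, L\^e and Mytnik \cite{HLM} gave a meaning to the drift in \eqref{brox} and showed that the equation has a unique strong solution. These works rest on the scale function, which has no substitute in higher dimensions.

The analogue of \eqref{brox} in $\RR^d$ is
\begin{equation}\label{sde0}
dX(t)=\lambda b(X(t))dt+d\cB(t),
\end{equation}
where $b$ is a stationary isotropic vector field with short range dependence, such as a mollified vector white noise. The process $r^{-1}X(r^2\,\cdot)$ has drift $\lambda r\,b(r\,\cdot)$, which resembles $\lambda r^{1-d/2}$ times a white noise. Thus the disorder grows with the scale when $d=1$, decays when $d\ge3$, and is unchanged when $d=2$. In the plane, the long time behavior of \eqref{sde0} and the construction of the equation with white noise drift are the same problem.

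For $d\ge3$ and weak disorder, diffusive behavior was proved by Bricmont and Kupiainen \cite{BK} for random walks and by Sznitman and Zeitouni \cite{SZ} for diffusions. Exit laws were studied in \cite{BZ,BB}; see also the survey \cite{Z}. All these proofs use the polynomial decay of the disorder. For $d=2$, formal renormalization group calculations \cite{DL,Luck,Fisher} predict that the disorder still decays, but only logarithmically, and that the motion is diffusive. To our knowledge this prediction has remained open.

Critical models have been treated when the drift has a special structure which makes the invariant measure explicit. The curl of the planar free field leads to logarithmic superdiffusion \cite{CHT,ABK1}. The gradient of a log-correlated field leads to subdiffusion \cite{BDG,DW,ABK2}. A general drift in \eqref{sde0} comes with no known invariant measure and no energy estimate.

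This paper makes three contributions. First, we prove the quenched invariance principle for $d=2$ and small $\lambda$. Second, we determine the logarithmic decay of the disorder, including its constant. Third, we show that for white noise drift the limit is independent of $\cB$. Hence mollification does not produce a planar counterpart of the strong solution of \cite{HLM}. (For other additive equations without strong solutions, with time dependent drifts, see \cite{HR}.)

The renormalization of transition kernels, with a separate control of traps, goes back to \cite{BK}. The use of operator norms on H\"older spaces is taken from \cite{SZ}. The second order coefficient that we compute is the one found in \cite{DL,Luck,Fisher}. Two further ingredients allow us to reach the critical dimension. One is a set of a priori estimates, which deduce strong bounds on traps from a merely qualitative closeness to Brownian motion. The other is the exact composition law of resolvents. It supplies a corrected coupling constant whose evolution can be computed with an error of fifth order, and this leaves room for small polynomial losses in every other estimate.

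\textbf{Notations:} $B(x,r)$ is the open disc and $\langle x\rangle=1+|x|$. We write $\|f\|_{\beta,O}$ for the sum of the supremum norm and the $\beta$-H\"older seminorm of $f$ on $O$, and omit $O$ when $O=\RR^2$. We fix a smooth radial function $\chi\ge0$, supported in $B(0,1)$, with integral one, and put $\chi_z=\chi(\cdot-z)$. Constants $c$, $C$, and those implied by $\lesssim$ and $O(\cdot)$, do not depend on $\lambda$ or on the scale.

\section{Main results}

We allow the diffusion matrix to be random too, as in \cite{SZ}. The environment is a pair $(a,b)$ of locally Lipschitz random fields on $\RR^2$, with law $\PP$. Here $b$ is a vector and $a$ is a symmetric matrix with $|a|\le1$. We assume the following.
\begin{itemize}
\item $\PP$ is invariant under translations, and under the map
\[
(a,b)\mapsto \big(Oa(O^{-1}\cdot)O^{-1},\,Ob(O^{-1}\cdot)\big),
\]
where $O$ is the quarter turn.
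\item The restrictions of $(a,b)$ to two sets at distance at least $1$ are independent.
\item $\EE\exp\big(c\sup_{B(0,1)}|b|^2\big)<\infty$ for some $c>0$.
\end{itemize}
For $0<\lambda\le1/2$ the equation
\begin{equation}\label{sde}
dX(t)=\lambda b(X(t))dt+\big(I+\lambda a(X(t))\big)^{1/2}d\cB(t)
\end{equation}
has a unique solution, which does not explode. We denote by $\cL$ its generator and by $\bP_x$, $\bE_x$ its law and expectation in a fixed environment. Throughout, $\be$ is an independent exponential variable with mean one.

\begin{theorem}[Quenched invariance principle]\label{thm.main}
There is $\lambda_0>0$, depending on $\PP$, such that for every $\lambda\le\lambda_0$ there is a constant $\sigma>0$ with the following property. For $\PP$-almost every environment, the law of $(t^{-1/2}X(ts),\,s\ge0)$ under $\bP_0$ converges, as $t\to\infty$, to the law of $\sigma$ times a standard planar Brownian motion. Moreover $|\sigma^2-1|\le2\lambda^{1/2}$ and $\EE\bE_0|X(t\be)|^2\sim2\sigma^2t$.
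\end{theorem}

The next result shows that, in contrast with $d\ge3$, the convergence is in general only logarithmic.

\begin{theorem}[Logarithmic correction]\label{thm.log}
Suppose that $\int\EE[b(0)\cdot b(x)]dx>0$. Then for all sufficiently small $\lambda>0$,
\[
\frac{\EE\,|\bE_0X(t\be)|^2}{\EE\bE_0|X(t\be)|^2}\sim\frac1{\log t}\qquad\text{as }t\to\infty .
\]
\end{theorem}

Now let $\xi=(\xi^1,\xi^2)$ be two independent white noises on $\RR^2$, independent of $\cB$. Let $\varrho$ be a smooth radial function with integral one, supported in $B(0,1/2)$, and put $\xi_n=\xi*n^2\varrho(n\,\cdot)$.

\begin{theorem}[Planar Brox equation]\label{thm.brox}
Fix a sufficiently small $\lambda>0$, and let $X_n$ solve
\[
dX_n(t)=\lambda\xi_n(X_n(t))dt+d\cB(t),\qquad X_n(0)=0 .
\]
The conditional law of $(X_n,\cB)$ given $\xi$ converges in probability to the law of $(\sigma\widetilde\cB,\cB)$, where $\sigma>0$ is a constant and $\widetilde\cB$ is a standard Brownian motion independent of $\cB$. In particular, no subsequence of $X_n$ converges in probability.
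\end{theorem}

\begin{remark}
The coupling $\lambda$ is small but fixed; it does not tend to zero with the scale. We do not treat strong disorder, lattice walks, or the question of recurrence.
\end{remark}

In Section \ref{sec.prelim} we state three propositions and deduce Theorem \ref{thm.main} from them. Theorems \ref{thm.log} and \ref{thm.brox} are proved in Sections \ref{sec.log} and \ref{sec.brox}. The three propositions are proved in Sections \ref{sec.apriori}, \ref{sec.size} and \ref{sec.flow}.

\section{Preliminaries and proof of Theorem \ref{thm.main}}\label{sec.prelim}

For $t\ge1$ and $D>0$ we compare the Markov kernels
\[
U_t=(1-t\cL)^{-1}\quad\text{and}\quad V^D_t=(1-tD\Delta)^{-1}.
\]
Thus $U_tf(x)=\bE_xf(X(t\be))$. With $d_t(x)=\bE_xX(t\be)-x$, we define the effective diffusivity and the effective disorder by
\[
D_t=\frac1{4t}\EE\bE_0|X(t\be)|^2,\qquad S_t=\frac1{2t^2}\int\EE[d_t(0)\cdot d_t(x)]dx .
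\]
To work \emph{at scale $t$} means to take $\sqrt t$ as the unit of length and $t$ as the unit of time. The range of dependence is then at most $1$. The following definitions refer to a given scale, and to a universal exponent $\beta\in(0,1/4]$ which is fixed in Lemma \ref{lem.holder}.

By a \emph{kernel} we mean a signed kernel $A(x,dy)$ which depends measurably on the environment, transforms with it under translations and the quarter turn, and has total variation bounded by a deterministic constant. Put
\[
|A|_z=\sup\{\|Af\|_{\beta,B(z,2)}:\|f\|_\beta\le1\},\qquad \|A\|_r=(\EE|A|_0^r)^{1/r}.
\]
We write $|A|^*_z$ and $\|A\|^*_r$ when the supremum is over $\|f\|_\infty\le1$. A kernel is \emph{$m$-local} if $Af(x)$ depends only on the restrictions of $f$ and of the environment to $B(x,m)$. We set
\[
[A]_{r,j}=\inf\Big\{\sum_{m\ge1}m^j\|A_m\|_r:\ A=\sum_{m\ge1}A_m,\ A_m\text{ is $m$-local}\Big\}.
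\]
Such a decomposition lets $A$ act on functions whose local H\"older norms grow polynomially.

If $A$ is $m$-local and $A'$ is $m'$-local, then $AA'$ is $(m+m')$-local and $|AA'|_0\lesssim|A|_0\max|A'|_z$, the maximum being over $z\in\ZZ^2$ with $|z|\le m+3$. Hence
\begin{equation}\label{product}
[AA']_{r'',j}\le C_j[A]_{r,j+2}[A']_{r',j},\qquad 1/r''=1/r+1/r'\le1 .
\end{equation}
For $r\ge4$, passing from scale $t$ to scale $R^2t$ multiplies these norms by at most $CR^{\beta+2/r}\le CR$.

For a kernel with $A1=0$ we define
\[
d(A)=A\,\mathrm{id},\qquad D(A)=\tfrac14\EE\big[A(|\cdot|^2)(0)\big],\qquad S(A)=\langle d(A),d(A)\rangle,
\]
where $\langle v,w\rangle=\frac12\int\EE[v(0)\cdot w(x)]dx$. This bracket is positive semidefinite. The field $d=d(A)$ is stationary, and the quarter turn symmetry gives
\begin{equation}\label{sym}
\EE d=0,\qquad \int\EE[d(0)\otimes d(x)]dx=S(A)\,I .
\end{equation}
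By locality, $|D(A)|\lesssim[A]_{1,2}$ and $|\langle d(A),d(A')\rangle|\lesssim[A]_{r,3}[A']_{r',3}$ for conjugate exponents $r,r'$. If $A=U_t-V_t^D$, then at scale $t$ we have $D(A)=D_t-D$ and $S(A)=S_t$.

Two scales are related by the resolvent identity. Fix $D$ and $0<\theta\le1$. Write $U$, $V$ and $A=U-V$ for the kernels with parameter $t$, and $U',V',A'$ for those with parameter $t/\theta$. Put
\begin{align*}
G&=\sum_{k\ge0}(1-\theta)^kU^k=I+(\theta^{-1}-1)U',\\
G_\theta&=\sum_{k\ge0}(1-\theta)^kV^k=I+(\theta^{-1}-1)V',\qquad \Gamma=(1-\theta)G_\theta .
\end{align*}
Then $\theta G$ and $\theta G_\theta$ are Markov kernels, and
\begin{equation}\label{resolvent}
U'=\theta GU,\qquad A'=\theta GAG_\theta,\qquad G=G_\theta+GA\Gamma .
\end{equation}

\begin{definition}
Fix $\eta>0$. A length $r$ is \emph{regular} if, with $\PP$-probability at least $1-\eta$, for every $|y|\le2r$ the law of $r^{-1}X(r^2\,\cdot)$ under $\bP_y$ is within Prokhorov distance $\eta$ of the law of standard Brownian motion started at $y/r$. We say that $\bG(t)$ holds if every $r\in(0,10\sqrt t\,]$ is regular.
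\end{definition}

For each $\eta$, the property $\bG(1)$ holds when $\lambda$ is small. The first proposition turns this qualitative information into estimates.

\begin{proposition}\label{prop.apriori}
For all $\kappa\in(0,1/4]$ and $\bar q<\infty$ there is $\eta>0$ such that the following holds if $\lambda$ is small, $t\ge1$ and $\bG(t)$ is satisfied.
\begin{enumerate}[\rm(i)]
\item At scale $t$ we have $\|U_t\|^*_{\bar q}\lesssim1$, and there are $m$-local kernels $0\le U_t^{(m)}\le U_t$ with $\|U_t-U_t^{(m)}\|^*_{\bar q}\lesssim e^{-cm}$.
\item In the original units, $\|\sup_yU_t(y,B(0,\rho))\|_{L^{\bar q}}\lesssim(\rho/\sqrt t)^{2-\kappa}$ for $1\le\rho\le\sqrt t$.
\end{enumerate}
\end{proposition}

We now fix an even integer $q\ge100/\beta$, then $\kappa=\beta/100$ and $\bar q=300q/\kappa$, and then $\eta$ as in the proposition. The threshold $\lambda_0$ is chosen last. Our measure of the distance to Brownian motion is
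\[
\delta(t)=\|U_t-V_t^{D_t}\|_q\qquad\text{at scale }t .
\]

\begin{lemma}\label{lem.tune}
Assume $\bG(t)$. Let $D\in[1/4,1]$ and $A=U_t-V^D_t$, at scale $t$. For each $K\ge1$ there is a $K$-local kernel $\hat A$ with $\hat A1=0$ and $[A-\hat A]_{\bar q,j}\le C_je^{-cK}$ for all $j$. If $\|A\|_q\le h$ and $h$ is small, then
\[
[A]_{q,j}\le C_jh|\log h|^j,\qquad \delta(t)+|D_t-D|\lesssim h|\log h|^2 .
\]
\end{lemma}

\begin{proof}
Let $A^{(m)}$ be $U_t^{(m)}$ minus the kernel $V_t^D$ truncated at distance $m$. The kernel $A^{(m)}-(A^{(m)}1)I$ is $m$-local, kills constants, and is within $Ce^{-cm}$ of $A$ in $\|\cdot\|_{\bar q}$. Telescoping over $m\ge K$ gives the first claim. The choice $K=C|\log h|$ gives the second. Finally $|D_t-D|\lesssim[A]_{q,2}$ and $\|V_t^D-V_t^{D_t}\|_q\lesssim|D_t-D|$.
\end{proof}

The second proposition says that $S_t$ is the only part of the perturbation which does not contract.

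\begin{proposition}\label{prop.size}
Let $t\ge1$ and $R\ge2$. Assume $\bG(R^2t)$ and $D_t\in[1/4,1]$. Then, at scale $R^2t$,
\[
\|U_{R^2t}-V^{D_t}_{R^2t}\|_q\lesssim R^{\beta/8}\sqrt{S_t}+R^{-\beta/8}\delta(t)+R^6\delta(t)^2+R^{-100}.
\]
\end{proposition}

The third describes the evolution of $D_t$ and $S_t$.

\begin{proposition}\label{prop.flow}
Let $\epsilon$ be small, $1\le t\le t'$, and $\ell=\log(t'/t)\le\epsilon^{-3/2}$. Assume $\bG(t')$, $D_t\in[1/3,2/3]$, and $\delta(s)\le\epsilon^{0.96}$ for $t\le s\le t'$. Then
\[
|D_{t'}-D_t|\lesssim\epsilon^{1.35},\qquad \Big|S_{t'}-S_t+\frac{\ell S_t^2}{8\pi D_t^2}\Big|\lesssim\epsilon^{2.7}.
\]
\end{proposition}

We also need the usual passage from resolvents to paths.

\begin{lemma}\label{lem.paths}
Let $Y_n$ be non-exploding diffusions with generators $\cL_n$ and $Y_n(0)=y_n\to y$. Suppose that $(1-\cL_n)^{-1}f\to(1-D\Delta)^{-1}f$ locally uniformly for all $f\in C_c^\infty$. Then $Y_n$ converges in law to the Brownian motion with generator $D\Delta$ started at $y$.

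Consequently, if $\delta(t)$ and $|D_t-\frac12|$ are small enough in terms of $\eta$, then every $r\in[\sqrt t,20\sqrt t\,]$ is regular.
\end{lemma}

\begin{proof}
For $\varphi\in C_c^\infty$ put $f=\varphi-D\Delta\varphi$ and $u_n=(1-\cL_n)^{-1}f$. Then $u_n\to\varphi$ and $\cL_nu_n=u_n-f\to D\Delta\varphi$, boundedly and locally uniformly. Also $u_n(Y_n)-\int_0^\cdot\cL_nu_n(Y_n)ds$ is a martingale. Taking bump functions for $\varphi$, we see that the probability of moving a distance $r$ within time $h$ is at most $C_rh+o(1)$, locally uniformly in the starting point. By Aldous' criterion, the processes stopped on leaving a disc are tight. Every limit solves the martingale problem for $D\Delta$ until it reaches the boundary of the disc. Letting the disc grow proves the first claim.

Arguing by contradiction, we obtain an integer $n$ with the following property. If $|D-\frac12|\le1/n$ and $|U_t-V^D_t|_z\le1/n$ for all $z\in\ZZ^2\cap B(0,n)$, then the required Prokhorov bounds hold for all $r\in[\sqrt t,20\sqrt t\,]$. Markov's inequality gives the second claim.
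\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main}]
Put $\epsilon(t)=(\lambda^{-2}+\log t)^{-1/2}$. We shall prove that for all $t\ge1$,
\begin{equation}\label{induction}
\delta(t)\le\epsilon(t)^{0.96},\qquad |D_t-\tfrac12|\le\lambda^{1/2}.
\end{equation}

\emph{Initial scales.} At scale $t$ we have $U_t-V_t^{1/2}=U_t(\cL-\frac12\Delta)V_t^{1/2}$. For $\|f\|_\beta\le1$, the Schauder estimate bounds $(\cL-\frac12\Delta)V_t^{1/2}f(x)$ by $C\lambda(1+\sqrt t\,|b(\sqrt t x)|)$. So under $\bG(t)$, Proposition \ref{prop.apriori}(i) gives
\begin{equation}\label{initial}
\|U_t-V_t^{1/2}\|_q\lesssim\lambda t .
\end{equation}
By Lemma \ref{lem.tune}, \eqref{induction} holds for $t=1$, and $|D_1-\frac12|\le\lambda^{0.96}$. Also $d_1=\lambda U_1b$. By Proposition \ref{prop.apriori}(i), $U_1b(x)$ is bounded in $L^4$ and is within $Ce^{-cm}$ in $L^4$ of a function of the environment in $B(x,m)$. Hence $S_1\lesssim\lambda^2$.

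Suppose now that \eqref{induction} holds on $[1,t_*]$. By Lemma \ref{lem.paths}, $\bG(4t_*)$ holds.

\emph{The flow up to $t_*$.} Define $t_0=1$, $\epsilon_k=\epsilon(t_k)$ and $\log(t_{k+1}/t_k)=\epsilon_k^{-3/2}$. Then $\epsilon_{k+1}^{-2}=\epsilon_k^{-2}(1+\epsilon_k^{1/2})$, so that $\epsilon_k^{1.35}\lesssim\epsilon_k^{0.85}-\epsilon_{k+1}^{0.85}$. Proposition \ref{prop.flow}, applied on each of these blocks, gives
\begin{equation}\label{Dcauchy}
|D_{t}-D_s|\lesssim\epsilon(s)^{0.85},\qquad 1\le s\le t\le t_* .
\end{equation}
For $y_k=S_{t_k}/\epsilon_k^2$ it gives, as long as $y_k$ is bounded and $t_{k+1}\le t_*$,
\begin{equation}\label{logistic}
y_{k+1}=y_k+\epsilon_k^{1/2}\Big(y_k-\frac{y_k^2}{8\pi D_{t_k}^2}+O(\epsilon_k^{0.2})\Big).
\end{equation}
The increments are small, and they are negative when $y_k\ge30$. Thus $y_k$ never exceeds $\max(y_0,30)+1$. Applying the proposition to partial blocks as well, we get
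\begin{equation}\label{Sbound}
S_t\lesssim\epsilon(t)^2,\qquad 1\le t\le t_* .
\end{equation}

\emph{The next scales.} Let $t_*<t\le4t_*$, $\epsilon=\epsilon(t)$ and $R=\epsilon^{-1/100}$. If $t\le R^2$, then $t\le2\lambda^{-1/50}$ and $\epsilon\ge\lambda/2$, and \eqref{induction} follows from \eqref{initial} and Lemma \ref{lem.tune}. Otherwise $s=t/R^2$ lies in $[1,t_*]$ and $\epsilon(s)\le2\epsilon$. By Proposition \ref{prop.size} and \eqref{Sbound},
\[
\|U_t-V_t^{D_s}\|_q\lesssim\epsilon^{0.96+\beta/800}.
\]
For small $\lambda$, Lemma \ref{lem.tune} now gives $\delta(t)+|D_t-D_s|\le\epsilon^{0.96}$. Together with \eqref{Dcauchy} this yields \eqref{induction} at $t$. By induction, \eqref{induction}, \eqref{Dcauchy} and \eqref{Sbound} hold at all scales.

\emph{Conclusion.} By \eqref{Dcauchy}, $D_t$ converges to a limit $\sigma^2/2$. Moreover $\sum_n\delta(2^n)^q<\infty$. Hence almost surely $|U_{2^n}-V_{2^n}^{\sigma^2/2}|_z\to0$ for every $z\in\ZZ^2$, the norm being taken at scale $2^n$. Lemma \ref{lem.paths} gives the invariance principle along $t=2^n$. General $t$ follow because rescaling paths by a factor in a compact range is jointly continuous and preserves the law of the limit.
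\end{proof}

\section{Logarithmic correction -- Proof of Theorem \ref{thm.log}}\label{sec.log}

As $\lambda\to0$ we have $U_1b(x)\to V_1^{1/2}b(x)$ almost surely. The bounds on $U_1b$ noted after \eqref{initial} are uniform in $\lambda$. Therefore
\[
y_0=\langle U_1b,U_1b\rangle\longrightarrow\langle b,b\rangle>0 .
\]
Put $y_*=\min(\langle b,b\rangle/2,1)$. For small $\lambda$ we have $y_0\ge y_*$, and the increment in \eqref{logistic} is positive when $y_k\in[y_*/2,y_*]$. So $y_k\ge y_*/2$ for all $k$. The step sizes $\epsilon_k^{1/2}$ tend to zero and have infinite sum. Hence $y_k$ converges to the positive zero of $y-y^2/(8\pi D_\infty^2)$, where $D_\infty=\sigma^2/2$. Using Proposition \ref{prop.flow} inside the blocks, we obtain
\begin{equation}\label{Sasymp}
S_t\sim\frac{8\pi D_\infty^2}{\log t}.
\end{equation}

We work at scale $t$, with $D=D_t$, $\epsilon=\epsilon(t)$, $R=\epsilon^{-1/8}$ and $\theta=R^{-2}$. Put $\alpha=\epsilon^{0.95}$, so that $[A]_{q,j}\le C_j\alpha$. By \eqref{resolvent},
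\[
A'=\theta G_\theta AG_\theta+\theta GA\Gamma AG_\theta .
\]
By \eqref{product}, the last term has $[\,\cdot\,]_{4,j}$-norm $O(R^6\alpha^2)=o(\epsilon)$ at scale $R^2t$. Write $d=d(A)$. Since $\theta G_\theta\,\mathrm{id}=\mathrm{id}$, the drift of $A'$ at the origin, in the units of the new scale, is
\[
R^{-1}G_\theta d(0)+o(\epsilon)=R\,V'd(0)+o(\epsilon)\qquad\text{in }L^2 .
\]
The Fourier transform of $\EE[d(0)\cdot d(x)]$ is $2S_t+O(\alpha^2|k|)$. Therefore
\[
R^2\,\EE|V'd(0)|^2=R^2\int\frac{2S_t+O(\alpha^2|k|)}{(1+DR^2|k|^2)^2}\frac{dk}{4\pi^2}=\frac{S_t}{2\pi D}+O(\alpha^2/R),
\]
and $\alpha^2/R=o(\epsilon^2)$. With $t'=R^2t$, \eqref{Sasymp} gives $\EE|d_{t'}(0)|^2\sim4D_\infty t'/\log t'$. Since $\EE\bE_0|X(t'\be)|^2\sim4D_\infty t'$, the theorem follows. \qed

\section{Planar Brox equation -- Proof of Theorem \ref{thm.brox}}\label{sec.brox}

Let $a=0$ and $b=\xi*\varrho$. The field $\xi_n$ has the law of $nb(n\,\cdot)$, so we must find the joint limit of $(X,\cB)$ at scale $t\to\infty$. Put
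\[
M_t(x)=t^{-1}\bE_x\big[(X(t\be)-x)\otimes\cB(t\be)\big].
\]

\emph{The mean of $M_t$.} Shift $\xi^k$ by a small multiple of a function $\psi\in C_c^\infty$, and differentiate $\EE d_t^i(0)$ with respect to the multiple. The Cameron--Martin and Girsanov formulas give
\[
\EE[d_t^i(0)\xi^k(\psi)]=\lambda\,\EE\bE_0\Big[X^i(t\be)\int_0^{t\be}(\psi*\varrho)(X(s))d\cB^k(s)\Big].
\]
Take $\psi=1_{B(0,n)}*\varrho$ and let $n\to\infty$. We get $\int\EE[d_t^i(0)b^k(x)]dx=\lambda t\,\EE M_t^{ik}(0)$. Integrated covariances satisfy the Cauchy--Schwarz inequality, so by \eqref{Sbound}
\begin{equation}\label{mobility}
|\EE M_t^{ik}(0)|\le\lambda^{-1}\sqrt{S_t}\longrightarrow0 .
\end{equation}

\emph{Concentration.} Fix $R$, put $\theta=R^{-2}$, and work at scale $t$ with $M=M_t$. By Lemma \ref{lem.local} below, the local suprema of $|M|$ are bounded in $L^q$. By the same lemma, $M(x)$ is exponentially close to a function of the environment in $B(x,m)$, namely the one obtained by stopping $X$ on leaving this disc. By Proposition \ref{prop.apriori}(i), the field $UM$ then has local H\"older norms bounded in $L^4$ and exponentially decaying correlations, uniformly in $t$.

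The time $R^2\be$ is a geometric sum of exponential times with mean one. Let $s_k$ be the partial sums. By the Markov property,
\[
M_{R^2t}(x)=\theta\sum_{k\ge0}(1-\theta)^k\,\bE_x\big[M(X(s_k))+d(A)(X(s_k))\otimes\cB(s_k)\big].
\]
We estimate suprema over $B(0,R)$ in $L^1(\PP)$. The terms containing $d(A)$ sum to at most $C_R(G|d(A)|^2)^{1/2}$, which tends to zero as $t\to\infty$. The other terms sum to
\[
\theta GM=\theta M+\theta(1-\theta)UM+(1-\theta)^2U'UM .
\]
The first two summands are $O(1/R)$, and $(U'-V')UM\to0$ as $t\to\infty$. The field $V'UM$ has variance $O(R^{-2})$ and gradient $O(R^{-1})$ in $L^4$. So it is uniformly close to its mean on $B(0,R)$ when $R$ is large. Letting $t\to\infty$ and then $R\to\infty$, and using \eqref{mobility}, we conclude that $M_t\to0$ at scale $t$, locally uniformly and in probability.

\emph{The limit.} Every sequence of scales has a subsequence along which, almost surely, $M_t\to0$ and $\bE_x|X(\be)-x|^2\to2\sigma^2$ locally uniformly, and the hypothesis of Lemma \ref{lem.paths} holds. Let $(Y,\cB)$ be a limit in law under $\bP_0$, with natural filtration $\mathcal F_s$. By the proof of that lemma, $Y/\sigma$ and $\cB$ are $\mathcal F_s$-Brownian motions. The Markov property and $M_t\to0$ give
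\[
0=E\big[(Y(s+\be)-Y(s))\otimes(\cB(s+\be)-\cB(s))\,\big|\,\mathcal F_s\big]
=e^sE\Big[\int_s^\infty e^{-u}d[Y,\cB]_u\,\Big|\,\mathcal F_s\Big].
\]
Thus $\int_0^se^{-u}d[Y,\cB]_u$ is a continuous martingale of finite variation, and so $[Y,\cB]=0$. By L\'evy's theorem, $Y$ and $\cB$ are independent.

A limit in probability of a subsequence of $X_n$ would be a function of $(\xi,\cB)$. Since $\sigma>0$, this is incompatible with the limit law just found. \qed

\section{Proof of Proposition \ref{prop.apriori}}\label{sec.apriori}

In this section we use the original units, assume $\bG(t)$, and put $L=\sqrt t$. A family of random variables \emph{has bounded moments} if, for each $n$, its $L^n$ norms are at most $C_n$ once $\eta$ and $\lambda$ are small enough in terms of $n$ and $\kappa$. Here $C_n$ does not depend on $t$, $\eta$ or $\lambda$. Only finitely many values of $n$ will be used.

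Let $\tau(x,r)$ be the exit time from $B(x,r)$, and set
\begin{align*}
T(x,r)&=\sup_y\bE_y\tau(x,r),\\
H(x,r)&=-\log\inf_{y,z\in\bar B(x,r)}\bP_y\big(X\text{ hits }\bar B(z,r/10)\text{ before }\tau(x,2r)\big).
\end{align*}
Let $\mathbb A(x,r)$ be the annulus $\{y:r/2<|y-x|<2r\}$. Let $o(x,r)$ be the supremum, over starting points with $|y-x|=r$, of the probability of leaving it through the inner circle divided by the probability of leaving it through the outer circle.

Comparison with Brownian motion gives a universal $c_0\in(0,1)$ with the following property. If $\eta$ is small, then for each $x$ and each $r\le10L$, with probability at least $1-\eta$:
\begin{enumerate}[\rm(a)]
\item $H(x,r)\le1/c_0$ and $T(x,r)\le r^2/c_0$;
\item $o(x,r)\le2^{\kappa/4}$;
\item for $|y-x|=r$, with $\bP_y$-probability at least $c_0$ the path traces a loop around the inner circle of $\mathbb A(x,r)$ before leaving this annulus;
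\item $\bE_ye^{-\tau(x,2r)/r^2}\le1-c_0$ for $|y-x|\le r$.
\end{enumerate}
For $T$ one applies the Markov property to a lower bound on $\bP_y(\tau(x,r)\le r^2)$. For (c) one uses a thin tube around a curve which crosses itself. Each property depends only on the environment in the disc or annulus involved.

On bounded scales $r\le r_0$, uniform ellipticity and Girsanov's theorem give
\begin{equation}\label{micro}
H(x,r)\le C(1+\zeta_x^2),\qquad T(x,r)\le Cr^2e^{C\zeta_x^2},\qquad \zeta_x=\lambda\sup_{B(x,2r_0)}|b| .
\end{equation}

\subsection{Traps}

\begin{lemma}\label{lem.H}
The variables $e^{H(x,r)}$, $r\le10L$, have bounded moments.
\end{lemma}

\begin{proof}
Let $u(y)$ be the probability of hitting a given closed set before leaving an open set $O$. If $x,x'$ are neighbors in $(\rho/2)\ZZ^2$ and $B(x,2\rho)\subset O$, the strong Markov property gives
\begin{equation}\label{chain}
\inf_{\bar B(x,\rho)}u\ge e^{-H(x,\rho)}\inf_{\bar B(x',\rho)}u .
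\end{equation}
We apply this to the target $\bar B(z,r/10)$ and $O=B(0,2r)$, with $\rho=r/N$ and $N$ large. There are $cN$ disjoint horizontal grid segments from $B(z,r/20)$ to the boundary of $[-1.3r,1.3r]^2$. There are also $cN$ disjoint square grid circuits between $[-1.2r,1.2r]^2$ and that boundary. Choose the segment and the circuit on which the sum of $H(\cdot,\rho)$ is smallest, and iterate \eqref{chain} along them. A path from $\bar B(0,r)$ must hit the circuit before leaving $O$. Therefore
\[
H(0,r)\le\frac CN\sum_{x\in(\rho/2)\ZZ^2\cap B(0,2r)}H(x,\rho).
\]
If $\rho\ge1$, the sum splits into a universal number of sums of independent variables. By H\"older's inequality we can fix a universal $N$ such that, for all $n$,
\[
\EE e^{2nH(0,r)}\le\big(\EE e^{nH(0,r/N)}\big)^{CN^2},\qquad r\ge N .
\]
On the other hand, (a) gives
\[
\EE e^{nH(0,r)}\le e^{n/c_0}+\eta^{1/2}\big(\EE e^{2nH(0,r)}\big)^{1/2}.
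\]
For small $\eta$ and $\lambda$, the bound $\EE e^{nH(0,r)}\le2e^{n/c_0}$ therefore holds for $r\le N$ by \eqref{micro}, and it passes from $r/N$ to $r$.
\end{proof}

\begin{lemma}\label{lem.occ}
For $1\le\rho\le r/2\le5L$ we have
\[
\sup_y\bE_y\int_0^{\tau(x,r)}1_{B(x,\rho)}(X(s))ds\le T(x,2\rho)N(x,\rho,r),
\]
where the variables $(\rho/r)^{\kappa/2}N(x,\rho,r)$ have bounded moments.
\end{lemma}

\begin{proof}
Put $r_j=2^j\rho$ and $o_j=o(x,r_j)$, and let $k$ be the least integer with $r_k\ge r$. Define $\psi(l)=\sum_{i=0}^{l-1}\prod_{j=1}^io_j$. Record the indices of the successive distinct circles $\partial B(x,r_j)$ visited by $X$. By the definition of $o_j$, the function $\psi$ of this index is a submartingale until the index reaches $0$ or $k$. So from any point of $\partial B(x,2\rho)$, the probability of leaving $B(x,r)$ before hitting $\bar B(x,\rho)$ is at least $1/\psi(k)$. This proves the inequality with $N=\psi(k)$.

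We apply \eqref{chain} on the scale $r_j/100$ to the probability of leaving $B(x,2r_j)$ before hitting $\bar B(x,r_j/2)$. It bounds $\log o_j$ by a sum of boundedly many variables $H$. Thus $o_j$ has bounded moments. By (b), $\|o_j\|_{L^{3n}}\le2^{\kappa/2}$ for small $\eta$. The $o_j$ with $j$ in a given class modulo $3$ are independent. Hence $\|o_1\cdots o_i\|_{L^n}\le2^{i\kappa/2}$, and we sum over $i$.
\end{proof}

\begin{lemma}\label{lem.T}
The variables $r^{-2}T(x,r)$, $1\le r\le2L$, have bounded moments.
\end{lemma}

\begin{proof}
Fix $n\ge20$ and a large constant $u_0$. We prove by induction over dyadic ranges of $r$ that
\[
\PP(T(0,r)>ur^2)\le u^{-n}\qquad\text{for all }u\ge u_0 .
\]
For $u\le u_0^2$ this follows from (a) once $\eta\le u_0^{-2n}$. Let $u>u_0^2$ and $\rho=\max(r/u,1)$. Let $x$ range over $\rho\ZZ^2\cap B(0,2r)$, a set of at most $C(r/\rho)^2\le Cu^2$ points. Outside an event of probability $Cu^{-2n}$, all the variables $N(x,\rho,3r)$ are at most $u^{1/4}$. Then Lemma \ref{lem.occ} gives
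\[
T(0,r)\le u^{1/4}\sum_xT(x,2\rho).
\]

If $\rho=1$, then by \eqref{micro} all the terms of the sum are at most $u^{1/2}$ outside an event of probability $Cu^{-2n}$.

If $\rho>1$, we use the induction hypothesis at the levels $u^2$ and $u^{1/2}$. Outside an event of probability $Cu^{2-2n}$, all the terms are at most $4u^2\rho^2=4r^2$. By independence, outside an event of probability $C(u^{2-n/2})^3$ there are no three points, at mutual distance at least $5\rho$, whose terms exceed $4u^{1/2}\rho^2$. Then only boundedly many terms exceed this level.

In both cases $T(0,r)\le Cu^{3/4}r^2$ outside an event of probability $Cu^{-n-1}$. This closes the induction if $u_0$ is large.
\end{proof}

\subsection{Regularity and localization}

\begin{lemma}\label{lem.holder}
There are a universal $\beta\in(0,1/4]$ and a random variable $Y$ with bounded moments such that $\|u(L\,\cdot)\|_{\beta,B(0,1)}\le Y$ for every $u\in W^{2,3}_{\rm loc}(B(0,2L))$ with $|u|\le1$ and $|t\cL u|\le1$.
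\end{lemma}

\begin{proof}
Suppose that $\cL h=0$ and $0\le h\le1$ in $B(x,2s)$, and that $\mathbb A(x,s)$ satisfies (c). Replacing $h$ by $1-h$ if necessary, assume that $h(x)\ge1/2$. By the maximum principle, the component of $\{h>1/3\}$ containing $x$ reaches $\partial B(x,2s)$. It therefore meets every loop as in (c). Hence $h\ge c_0/3$ on $\partial B(x,s)$, and so on $B(x,s)$. Thus each annulus satisfying (c) reduces the oscillation of a harmonic function by the factor $1-c_0/3$.

Let $x\in B(0,L)$, $1\le\rho\le L$ and $r=\sqrt{\rho L}$. Let $\omega(x,\rho)$ be the supremum of $\osc_{B(x,\rho)}u$ over all $u$ as in the lemma. On $B(x,r)$, such a function differs from a harmonic function bounded by $1$ by at most $T(x,r)/t$. Hence
\[
\omega(x,\rho)\le2T(x,r)/t+2(1-c_0/3)^{\nu},
\]
where $\nu$ counts the annuli $\mathbb A(x,8^j\rho)\subset B(x,r)$, $j\ge0$, which satisfy (c). These events are independent. For given $n$ and small $\eta$, each annulus contributes a factor at most $1-c_0/4$ to the $L^n$ norm of $(1-c_0/3)^\nu$. By Lemma \ref{lem.T}, the variables $(L/\rho)^{2\beta}\omega(x,\rho)$ therefore have bounded moments for a universal $\beta$.

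Below the unit scale we use the interior gradient estimate for small perturbations of the Laplacian:
\[
|\nabla u|\lesssim(1+\zeta_x)(\omega(x,1)+1/t)\qquad\text{on }B(x,1/2).
\]
For dyadic $\rho$, taking the maximum over a net of $C(L/\rho)^2$ centers costs a factor $C(L/\rho)^{2/n}$ in $L^n$. For $n\ge4/\beta$ we can sum over $\rho$, and this proves the lemma.
\end{proof}

\begin{lemma}\label{lem.local}
For $1\le s\le t$ and every $n$, there are $c,C>0$, independent of $s$, such that
\[
\Big\|\sup_{|y|\le2\sqrt s}\bE_ye^{-\tau(0,m\sqrt s)/s}\Big\|_{L^n}\le Ce^{-cm},\qquad m\ge1 .
\]
\end{lemma}

\begin{proof}
Tile the plane by squares of side $\sqrt s$. Call the square with center $x$ good if (d) holds for $(x,\sqrt s)$. There are at most $C^k$ connected sets of $k$ squares which meet $B(0,3\sqrt s)$. By finite range dependence, each of them has half of its squares bad with probability at most $2^k\eta^{k/C}$. So for large $m$, outside an event of probability $Ce^{-m}$, every path from $\bar B(0,2\sqrt s)$ to $\partial B(0,m\sqrt s)$ meets at least $cm$ good squares.

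Run $X$ until it enters a good square, then until it leaves the corresponding disc $B(x,2\sqrt s)$, and repeat. Each crossing of a disc meets boundedly many squares. So at least $c'm-1$ crossings are completed before $\tau(0,m\sqrt s)$. Each of them contributes a factor $1-c_0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.apriori}]
(i) We work at scale $t$. If $|f|\le1$, then $u=U_tf$ satisfies $|u|\le1$ and $|\cL u|\le2$. So Lemma \ref{lem.holder} bounds $\|U_t\|^*_{\bar q}$.

Let $U^{z,m}$ be the resolvent of $X$ killed on leaving $B(z,m-1)$. Put $U_t^{(m)}=\int\chi_zU^{z,m}dz$ for $m\ge4$, and $U_t^{(m)}=0$ otherwise. This kernel is $m$-local. The function $u=(U_t-U^{z,m})f$ solves $\cL u=u$ in $B(z,2)$, and $|u(y)|\le\bE_ye^{-\tau(z,m-1)}$. Lemmas \ref{lem.holder} and \ref{lem.local} and the Cauchy--Schwarz inequality give the claim.

(ii) We may assume that $\rho\le L/2$. Put $m=(L/\rho)^{\kappa/4}$ and $s=t/m^2\ge\rho^2$. By \eqref{resolvent}, $U_t$ is a Markov kernel times $U_s$. Using the strong Markov property at the hitting time of $\bar B(0,\rho)$ and at $\tau(0,L)$, we get
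\[
\sup_yU_t(y,B(0,\rho))\le\sup_yU_s(y,B(0,\rho))\le\frac{T(0,2\rho)N(0,\rho,L)}s+\sup_{|y|\le\rho}\bE_ye^{-\tau(0,L)/s}.
\]
By Lemmas \ref{lem.occ}, \ref{lem.T} and \ref{lem.local}, the right side is $O((\rho/L)^{2-\kappa})$ in $L^{\bar q}$.
\end{proof}

\section{Proof of Proposition \ref{prop.size}}\label{sec.size}

We work at scale $t$ with $D=D_t$, $\theta=R^{-2}$ and $K=\lceil R^\kappa\rceil$. A prime on a norm means that it is taken at scale $R^2t$. A quantity is \emph{negligible} if it is $O(R^{-n})$ for every $n$. Let $\hat A$ be the $K$-local kernel of Lemma \ref{lem.tune}, and put $\hat\delta=\|\hat A\|_q$ and $\hat S=S(\hat A)$. Then $\hat\delta-\delta(t)$, $\hat S-S_t$ and $D(\hat A)$ are negligible.

\subsection{The linear term}

\begin{lemma}\label{lem.linear}
Up to a negligible error, the kernel $\Lambda=\theta G_\theta\hat AG_\theta$ satisfies
\[
\|\Lambda\|'_q\lesssim\hat S^{1/2}+K^4R^{-\beta/4}\hat\delta .
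\]
\end{lemma}

\begin{proof}
Let $\|f(R\,\cdot)\|_\beta\le1$ and $F=V'f$. By the Schauder estimate, $\widetilde F=F(R\,\cdot)$ is bounded in $C^{2+\beta}$. We have
\[
\Lambda f=\theta\hat Af+(1-\theta)\hat AF+(1-\theta)V'\hat Af+(1-\theta)^2R^2V'\hat AF .
\]
Let $Z=\sup_z\langle z/R\rangle^{-1}|\hat A|_z$. By stationarity, $\|Z\|_{L^q}\lesssim R^{2/q}\hat\delta$. Since $\hat A$ is $K$-local and kills constants,
\[
\|\hat Af\|_{\beta,B(z,2)}\lesssim KR^{-\beta}|\hat A|_z,\qquad \|\hat AF\|_{\beta,B(z,2)}\lesssim KR^{-1}|\hat A|_z .
\]
Passing to the H\"older norm of the new scale costs a factor $R^\beta$. At the new scale, $V'$ maps functions of linear growth boundedly into $C^\beta_{\rm loc}$. So the first three terms contribute at most $CK(R^{-2}+R^{\beta-1}+R^{-\beta})Z$ to $|\Lambda|'_0$.

For the last term put $\hat d=d(\hat A)$ and $Q(x)=\int\hat A(x,dy)(y-x)^{\otimes2}$. By Taylor's formula,
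\begin{equation}\label{taylor}
R^2\hat AF(Ry)=R\hat d(Ry)\cdot\nabla\widetilde F(y)+\tfrac12Q(Ry):\nabla^2\widetilde F(y)+O(K^3R^{-\beta}Z\langle y\rangle).
\end{equation}
The remainder is treated as above. By symmetry $\EE Q=2D(\hat A)I$, which is negligible. We may therefore replace $Q$ by $Q-\EE Q$.

Let $\varphi$ be supported in $B(0,1)$ with $\|\varphi\|_{C^2}\le1$. For real $n>0$, let $\Sigma_n$ be a component of $n^{-1}\int\hat d(x)\varphi(x/n)dx$. The field $\hat d$ is centered, has range of dependence $O(K)$, and is $O(K\hat\delta)$ in $L^q$. For $n\ge1$, \eqref{sym} gives
\[
\EE\Sigma_n^2\lesssim\hat S+K^5\hat\delta^2/n .
\]
For $3\le k\le q$, the $k$-th cumulant of $\Sigma_n$ is $O((K^3\hat\delta)^kn^{2-k})$. For $n<1$ we have the trivial bound $\|\Sigma_n\|_{L^q}\lesssim K\hat\delta$. Expressing the $q$-th moment through cumulants, we obtain for all $n>0$
\[
\|\Sigma_n\|_{L^q}\lesssim\hat S^{1/2}+K^3\hat\delta\,n^{-\beta/4}.
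\]
In the same way,
\[
\Big\|n^{-2}\int Q(x)\varphi(x/n)dx\Big\|_{L^q}\lesssim K^4\hat\delta\,n^{-\beta/4}.
\]

We now use Kolmogorov's criterion in H\"older--Besov spaces (see \cite{FM}) in the following form. Let $0<s<s'<2$ with $s'-s>2/q$. If a stationary field $v$ satisfies $\|\int v(y)h^{-2}\varphi(y/h)dy\|_{L^q}\le Nh^{-s}$ for all $h\le1$ and all $\varphi$ as above, then $\|\chi v\|_{C^{-s'}}$ is $O(N)$ in $L^q$. Taking $n=Rh$, we find that both
\[
\|\chi_zR\hat d(R\,\cdot)\|_{C^{-1-\beta/2}}\quad\text{and}\quad\|\chi_zQ(R\,\cdot)\|_{C^{-\beta/2}}
\]
are $O(\hat S^{1/2}+K^4R^{-\beta/4}\hat\delta)$ in $L^q$.

Multiplication is bounded from $C^{-s}\times C^{s'}$ to $C^{-s}$ when $s'>s>0$ \cite[Chapter 2]{BCD}. This applies to both products in \eqref{taylor}, since $\nabla\widetilde F\in C^{1+\beta}$ and $\nabla^2\widetilde F\in C^\beta$. Finally, $(1-D\Delta)^{-1}$ gains two derivatives, and its kernel decays exponentially. So it maps distributions in $C^{-1-\beta/2}$ supported in $B(z,1)$ to $C^\beta(B(0,2))$, with norm $O(e^{-c|z|})$. Integration over $z$ completes the proof.
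\end{proof}

\subsection{The nonlinear terms}

By \eqref{resolvent} and the identity $G=I+(1-\theta)UG$,
\[
A'=\big(I+(1-\theta)A+(1-\theta)^2UGA\big)\,\theta G_\theta AG_\theta .
\]
Put $\hat U=U_t^{(K)}$ and $\hat G=I+(R^2-1)U_{R^2t}^{(K)}$. Then $0\le\hat G\le G$, and $\hat G$ has range $KR$ and mass at most $R^2$. By \eqref{product} and Proposition \ref{prop.apriori}(i), $A'$ differs from
\[
\widetilde A=\big(I+(1-\theta)\hat A+(1-\theta)^2\hat U\hat G\hat A\big)\Lambda
\]
by a kernel whose norm $\|\cdot\|'_q$ is $O(R^Ce^{-cK})$, hence negligible.

Let $z$ range over $\ZZ^2\cap B(0,10KR)$, and call $z$ bad if $|\hat A|_z>R^{-2}$. Let $\mathcal E$ be the event that
\begin{itemize}
\item for all $z$, we have $|\hat A|_z\le K$, $|\hat U|^*_z\le K$ and $\sup_xG(x,B(z,1))\le K^2$;
\item there are no four bad points at mutual distance at least $2K+5$.
\end{itemize}
By Proposition \ref{prop.apriori}, the first condition fails with probability at most $CK^{2-\bar q}R^2\lesssim R^{-200q}$. By independence, the second fails with probability at most $C(K^2R^2(R^2\hat\delta)^q)^4$. Since $\|A'\|'_{2q}\lesssim1$, it follows that
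\begin{equation}\label{badevent}
\big\||A'|'_0\,1_{\mathcal E^c}\big\|_{L^q}\lesssim\PP(\mathcal E^c)^{1/(2q)}\lesssim R^{-100}+R^6\hat\delta^2 .
\end{equation}

Let $W$ be the maximum of $|\Lambda|'_y$ over $y\in\ZZ^2\cap B(0,20K)$. Then $\|W\|_{L^q}\lesssim K\|\Lambda\|'_q$. Let $w=\Lambda f$ with $\|f(R\,\cdot)\|_\beta\le1$. Since $\hat A$ is $K$-local and kills constants,
\[
\|\hat Aw\|_{\beta,B(z,2)}\lesssim KR^{-\beta}W|\hat A|_z .
\]
On $\mathcal E$ there are $O(K^2)$ bad points. Separating them from the others, we get on $B(0,2R+K+4)$
\[
|\hat G\hat Aw|\lesssim KR^{-\beta}W\,(R^2\cdot R^{-2}+K^2\cdot K\cdot K^2)\lesssim K^6R^{-\beta}W .
\]
Hence $\hat U\hat G\hat Aw$ has H\"older norm $O(K^7R^{-\beta}W)$ on each disc $B(z,2)$ which meets $B(0,2R)$. Passing to the new scale costs $R^\beta$. So $|\widetilde A|'_0\lesssim K^7W$ on $\mathcal E$. Together with \eqref{badevent} and Lemma \ref{lem.linear}, this gives
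\[
\|A'\|'_q\lesssim K^{12}\big(\hat S^{1/2}+R^{-\beta/4}\hat\delta\big)+R^6\hat\delta^2+R^{-100}.
\]
Since $K^{12}\lesssim R^{\beta/8}$, the proposition follows. \qed

\section{Proof of Proposition \ref{prop.flow}}\label{sec.flow}

We work at a given scale with a fixed $D\in[1/4,1]$. For an arbitrary kernel $A$ with $A1=0$, put
\[
\cR_k^\theta(A)=\theta G_\theta A(\Gamma A)^{k-1}G_\theta,\qquad w_k=(A\Gamma)^{k-1}d(A).
\]
The $\cR^\theta_k$ are the Taylor coefficients at $V$ of the map $\Phi_\theta(U)=\theta U(I-(1-\theta)U)^{-1}$, which is analytic near $V$ in the algebra of operators on bounded functions.

The Markov kernel $\theta G_\theta$ is a convolution which preserves affine functions and changes $|\cdot|^2$ by a constant. It follows that, in the units of the scale which is $1/\theta$ times larger,
\begin{equation}\label{newunits}
D(\cR_k^\theta)=D(A(\Gamma A)^{k-1}),\qquad \langle d(\cR_k^\theta),d(\cR_l^\theta)\rangle=\langle w_k,w_l\rangle,
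\end{equation}
where the right sides are in the old units. Thus the formal expansions of $D$ and $S$ at the new scale, up to degrees two and four, are
\begin{align*}
\mathsf D_\theta(A)&=D(A)+D(A\Gamma A),\\
\mathsf S_\theta(A)&=S(A)+2\langle w_1,w_2\rangle+\langle w_2,w_2\rangle+2\langle w_1,w_3\rangle .
\end{align*}
We shall use these polynomials for values of $\theta$ far too small for the expansion to converge. What matters is that they are bounded uniformly in $\theta$, apart from one explicit logarithm.

\subsection{The logarithmic term}

\begin{lemma}\label{lem.loop}
There is a universal $j$ such that, uniformly in $\theta\in(0,1]$,
\begin{gather*}
|D(A\Gamma A)|\lesssim[A]_{4,j}^2,\qquad |\langle w_1,w_2\rangle|\lesssim[A]_{4,j}^3,\\
\Big|\langle w_2,w_2\rangle+2\langle w_1,w_3\rangle+\frac{S(A)^2\log(1/\theta)}{8\pi D^2}\Big|\lesssim[A]_{4,j}^4 .
\end{gather*}
The corresponding bounds hold for the associated symmetric multilinear forms.
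\end{lemma}

\begin{proof}
In a decomposition $A=\sum A_m$ we may replace $A_m$ by $A_m-(A_m1)I$. For fixed $\theta$, all the forms are continuous by \eqref{product}. By polarization, it therefore suffices to treat an $m$-local kernel with $A1=0$ and $\|A\|_4=1$, with constants which are polynomial in $m$. We allow such constants in $O(\cdot)$ during this proof.

\emph{Step 1: localization.} Write $A=\bar A+A^\circ$ with $\bar A=\EE A$, and let $d=d(A)$. The kernel $\bar A$ is a convolution which kills affine functions. So $\bar A\Gamma$ is a convolution with total mass zero, and $\langle v,\bar A\Gamma w\rangle=0$. We may therefore replace the leftmost factor $A$ in $w_2$ and $w_3$ by $A^\circ$. Put
\[
A_z=\chi_zA^\circ,\qquad d_z=\chi_zd,\qquad v_z=\int d_z .
\]
These are centered and depend only on the environment in $B(z,m+1)$. By \eqref{sym}, with $S=S(A)$,
\begin{equation}\label{vcov}
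\int\EE[v_0\otimes v_z]dz=S\,I .
\end{equation}

We have $\Gamma f=(1-\theta)f+g*f$, where $g$ is $(1-\theta)^2$ times the Green function of $\theta-D\Delta$. Uniformly in $\theta$, $|\nabla g(x)|\lesssim|x|^{-1}$ and $|\nabla^2g(x)|\lesssim|x|^{-2}$. The function $\gamma(x)=\nabla g(x)1_{\{|x|>1\}}$ is odd, and
\begin{equation}\label{J}
J=\int|\gamma|^2=\frac{\log(1/\theta)}{4\pi D^2}+O(1).
\end{equation}
Let $h$ be supported in $B(z',1)$ with $\|h\|_\beta\le1$. In $C^\beta(B(z,m+2))$,
\[
\Gamma h(x)=\text{const}+\Big(\int h\Big)\gamma(z-z')\cdot x+O(\langle z-z'\rangle^{-2}).
\]
Consequently, in $C^\beta$,
\begin{equation}\label{multipole}
\begin{split}
A_z\Gamma h&=\Big(\int h\Big)\gamma(z-z')\cdot d_z+O\big(|A^\circ|_z\langle z-z'\rangle^{-2}\big),\\
\chi_z\bar A\Gamma h&=O(\langle z-z'\rangle^{-2}).
\end{split}
\end{equation}
Write $z_{ik}=z_i-z_k$. It follows that
\begin{align*}
I(z_1,z_2):=\int A_{z_1}\Gamma d_{z_2}&=(\gamma(z_{12})\cdot v_{z_1})\,v_{z_2}+O(\langle z_{12}\rangle^{-2}),\\
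I(z_1,z_2,z_3):=\int A_{z_1}\Gamma A_{z_2}\Gamma d_{z_3}&=(\gamma(z_{12})\cdot v_{z_1})(\gamma(z_{23})\cdot v_{z_2})\,v_{z_3}\\
&\quad+O\big(\langle z_{12}\rangle^{-2}\langle z_{23}\rangle^{-1}+\langle z_{12}\rangle^{-1}\langle z_{23}\rangle^{-2}\big).
\end{align*}
Here the errors carry the product of the local norms $|A^\circ|_{z_i}$. These estimates are deterministic. They remain valid when different factors are evaluated in different environments.

\emph{Step 2: terms with at most three centered factors.} Since $\bar A(|\cdot|^2)$ is constant, $D(\bar A\Gamma\bar A)=0$. Hence
\[
4D(A\Gamma A)=\int\EE\big[A^\circ\Gamma A_z(|\cdot|^2)(0)\big]dz .
\]
Only $|z|\le Cm$ contributes, so this is $O(1)$. Next,
\[
2\langle w_1,w_2\rangle=\iint\EE[v_0\cdot I(z_1,z_2)]dz_1dz_2 .
\]
The integrand vanishes if one of the three points is far from the other two. So this is $O(1)$ as well. The part of $2\langle w_1,w_3\rangle$ in which the middle factor is $\bar A$ equals
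\[
\iiint\EE\Big[v_0\cdot\int A_{z_1}\Gamma\chi_{z_2}\bar A\Gamma d_{z_3}\Big]dz_1dz_2dz_3 .
\]
Again $z_1$ and $z_3$ must be within $Cm$ of the origin. By \eqref{multipole} the integrand is then $O(\langle z_2\rangle^{-3})$, so the integral is $O(1)$.

\emph{Step 3: terms with four centered factors.} Consider the expectation of a multilinear expression in four centered local factors. To each of the three ways of pairing the factors, associate the expectation obtained by evaluating the two pairs in independent copies of the environment. The true expectation equals the sum over the three pairings unless all four points lie within distance $Cm$ of each other. Indeed, if one point is isolated, then all these expectations vanish. If the points form two distant pairs, then only that pairing survives. The exceptional configurations contribute $O(1)$, so we may replace each expectation by the sum over pairings.

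We begin with
\[
2\langle w_1,w_3\rangle=\iiint\EE[v_0\cdot I(z_1,z_2,z_3)]dz_1dz_2dz_3+O(1).
\]
The pairing $\{0,z_1\},\{z_2,z_3\}$ integrates to zero, because $\EE[A^\circ\Gamma d]=0$ by the quarter turn symmetry. The pairing $\{0,z_3\},\{z_1,z_2\}$ also integrates to zero, because $\EE[A^\circ\Gamma A^\circ]$ is a convolution with total mass zero. These integrals converge absolutely since $\theta>0$.

In the pairing $\{0,z_2\},\{z_1,z_3\}$, both $z_2$ and $z_{13}$ are at most $Cm$ in length. Up to an error $O(\langle z_1\rangle^{-3})$, the integrand is
\[
\sum_{i,k,l}\gamma_l(z_1)\gamma_k(-z_1)\,\EE[v_0^iv_{z_2}^k]\,\EE[v_{z_1}^lv_{z_3}^i].
\]
By \eqref{vcov} we obtain $2\langle w_1,w_3\rangle=-S^2J+O(1)$.

Similarly, $2\langle w_2,w_2\rangle$ is the integral over $z_1,z_2,z_3$ of
\[
\EE[I(0,z_1)\cdot I(z_2,z_3)]-\EE I(0,z_1)\cdot\EE I(z_2,z_3).
\]
The subtraction removes the pairing $\{0,z_1\},\{z_2,z_3\}$. Up to errors $O(\langle z_1\rangle^{-3})$, the other two pairings give
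\begin{gather*}
\sum_{i,k,l}\gamma_k(-z_1)\gamma_l(-z_1)\,\EE[v_0^kv_{z_2}^l]\,\EE[v_{z_1}^iv_{z_3}^i],\\
\sum_{i,k,l}\gamma_k(-z_1)\gamma_l(z_1)\,\EE[v_0^kv_{z_3}^i]\,\EE[v_{z_1}^iv_{z_2}^l].
\end{gather*}
Their integrals are $2S^2J$ and $-S^2J$. Hence $\langle w_2,w_2\rangle=\frac12S^2J+O(1)$. Altogether
\[
\langle w_2,w_2\rangle+2\langle w_1,w_3\rangle=-\tfrac12S^2J+O(1),
\]
and \eqref{J} completes the proof.
\end{proof}

\subsection{Summation over scales}

Let $D=D_t$ and $\alpha=\epsilon^{0.95}$. Choose $t=t_0\le t_1\le\dots\le t_N=t'$ with $t_{n+1}\le2t_n$ and $N\le2\ell+1$. Put $\theta_n=t_n/t'$, and let $A_n=U_{t_n}-V^D_{t_n}$, considered at scale $t_n$. We define the corrected quantities
\[
\widetilde D_n=\mathsf D_{\theta_n}(A_n),\qquad
\widetilde S_n=\mathsf S_{\theta_n}(A_n)+\frac{S(A_n)^2\log(1/\theta_n)}{8\pi D^2}.
\]
By Lemma \ref{lem.loop}, these are polynomials in $A_n$ whose multilinear forms are bounded for the norm $[\,\cdot\,]_{4,j}$, uniformly in $\theta_n$.

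Suppose that $|D_{t_n}-D|\le\epsilon$, which is true for $n=0$. By Lemma \ref{lem.tune}, $[A_n]_{q,i}\le C_i\alpha$ for every $i$. Let $\vartheta=t_n/t_{n+1}\in[\frac12,1]$ and $B_k=\cR_k^\vartheta(A_n)$. Iterating \eqref{resolvent} with the parameter $\vartheta$ gives the exact formula
\[
A_{n+1}=B_1+B_2+B_3+\vartheta G(A_n\Gamma)^3A_nG_\vartheta .
\]
By \eqref{product} and Proposition \ref{prop.apriori}(i), the four terms have $[\,\cdot\,]_{4,j}$-norms $O(\alpha)$, $O(\alpha^2)$, $O(\alpha^3)$ and $O(\alpha^4)$. In particular, for $k=n$ and $k=n+1$,
\begin{equation}\label{corrected}
\widetilde D_k=D_{t_k}-D+O(\alpha^2),\qquad \widetilde S_k=S_{t_k}+O(\alpha^3),\qquad S_{t_k}=O(\alpha^2).
\end{equation}

We now use the composition law $\Phi_{\theta_n}=\Phi_{\theta_{n+1}}\circ\Phi_\vartheta$. Comparing Taylor coefficients in $s$ and using \eqref{newunits}, we find
\begin{align*}
\mathsf D_{\theta_{n+1}}(sB_1+s^2B_2+s^3B_3)&=\mathsf D_{\theta_n}(sA_n)\pmod{s^3},\\
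\mathsf S_{\theta_{n+1}}(sB_1+s^2B_2+s^3B_3)&=\mathsf S_{\theta_n}(sA_n)\pmod{s^5}.
\end{align*}
Here the left sides are taken at scale $t_{n+1}$. By \eqref{newunits} we also have $S(B_1)=S(A_n)$.

Insert the formula for $A_{n+1}$ into the polynomials which define $\widetilde D_{n+1}$ and $\widetilde S_{n+1}$. The identities above determine the terms of low order. All other terms are controlled by the uniform multilinear bounds. We obtain
\begin{equation}\label{onestep}
\widetilde D_{n+1}=\widetilde D_n+O(\alpha^3),\qquad
\widetilde S_{n+1}=\widetilde S_n-\frac{S_{t_n}^2\log(t_{n+1}/t_n)}{8\pi D^2}+O(\alpha^5).
\end{equation}

Summing the first relation and using \eqref{corrected}, we get
\[
|D_{t_{n+1}}-D|\lesssim\alpha^2+N\alpha^3\lesssim\epsilon^{1.35}.
\]
For small $\epsilon$ this is at most $\epsilon$. By induction, the estimates above hold for all $n<N$, and the first claim of the proposition is proved.

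Summing the second relation in \eqref{onestep} gives first $S_{t_n}=S_t+O(\alpha^3+N\alpha^4)$ for all $n$. Inserting this in the same sum, we arrive at
\[
S_{t'}=S_t-\frac{\ell S_t^2}{8\pi D^2}+O(\alpha^3+N\alpha^5+N^2\alpha^6).
\]
The error is $O(\epsilon^{2.7})$, which proves the second claim. \qed

\end{document}
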